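\documentclass[11pt,leqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathop{\rm E}\nolimits}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\ceil}[1]{\left\lceil#1\right\rceil}

\begin{document}

\title{Rounding an Equilibrium without Finding It:\\
  \large Approximate Nash Equilibria in Time $N^{\tilde O(\log m/\eps^2)}$
  for Any Number of Players}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
  We give a Las Vegas algorithm that finds an $\eps$-Nash equilibrium of an
  $n$-player, $m$-action game of size $N=nm^n$ in expected time
  $N^{O(\log m\,\log\log m/\eps^2)}$.
  Earlier exponents grew with the number of players.
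  This one does not, and it is close to the exponent believed necessary
  for two players.
  The algorithm is a form of oblivious rounding: it uses exponential weights
  to imitate sampling from an equilibrium that it never computes.
  The analysis also shows that small random bonuses on the actions
  make every exact equilibrium sparse.
\end{abstract}

\section{Introduction}

\paragraph{Sampling from an Equilibrium:}
The fastest known general schemes for approximating Nash equilibria
rest on randomized rounding.
Each player draws $k$ actions from an exact equilibrium
and plays uniformly among them.
For large enough $k$ the result is likely to be an $\eps$-equilibrium,
so one can be found by trying all outcomes, in time $N^{O(k)}$.
With two players, $k=O(\log m/\eps^2)$ suffices \cite{LMM}.
With $n$ players, a union bound raises this to about
$(\log m+\log n)/\eps^2$ \cite{BP,BBP}.
This leaves a question, raised by the discussions in \cite{BP,AB}:
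must the exponent in the running time grow with the number of players?
We show that it need not, and that the two-player exponent suffices
for every $n$, up to a factor of $\log\log m$.

\paragraph{Oblivious Rounding:}
Young \cite{Young} observed that an algorithm can keep pace
with the rounding of an optimal solution that it does not know,
because the pessimistic estimator in the proof
can be made to depend only on the choices made so far.
We apply this idea to equilibria, with two changes.
(1) No greedy choice is available, so we use the estimator
to \emph{guess} each new sample, and we bound the probability
that the guesses succeed.
(2) The equilibrium that we round belongs to a randomly perturbed game.
Averaging over the perturbation removes the last dependence on $n$.

\paragraph{Flavor of the Algorithms:}
The players play a short repeated game, without seeing each other's payoffs.
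In our first algorithm, each player draws her next action with probability
exponential in its payoff against the others' past frequencies.
In our second, she usually repeats an earlier action,
chosen by a P\'olya urn, and consults the exponential weights
only when the urn calls for a new one.
The final frequencies are then tested.
If they are not an $\eps$-equilibrium, play starts over.

\paragraph{Problem Definitions:}
There are $n\ge2$ players. Player $i$ has $m_i\ge 2$ actions
and a table $u_i$ of rational payoffs in $[0,1]$.
Put $N=n\prod_i m_i$ and $M=\sum_i m_i$.
A \emph{profile} $x$ gives each player a distribution $x_i$ on her actions.
For a function $F$ of the players' actions, $F(x)$ is its expectation
when they play independently according to $x$.
We write $u_{i,a}(x)$ for the expected payoff of action $a$ to player $i$.
It does not depend on $x_i$.

Fix a rational $\eps\in(0,1]$.
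The profile $x$ is an \emph{$\eps$-equilibrium} if
$u_i(x)\ge \max_a u_{i,a}(x)-\eps$ for all $i$.
It is an \emph{$\eps$-well-supported} equilibrium, which is stronger, if
$u_{i,a}(x)\ge\max_{a'} u_{i,a'}(x)-\eps$ whenever $x_{i,a}>0$.
Its \emph{total support} is the number of pairs $(i,a)$ with $x_{i,a}>0$.
Inside $O(\cdot)$, every logarithm is taken to be at least $1$.

\paragraph{Complexity:}
Our main result, Theorem~\ref{main}, finds an $\eps$-well-supported
equilibrium in expected time
\[
  \exp\Big(O\Big(\eps^{-2}\sum_i \log^2 m_i\,\log\log m_i\Big)\Big)
\]
times a polynomial in the input length.
Each player thus contributes a factor
that depends only on $\eps$ and her own number of actions.
Table~\ref{results} compares the bounds when every $m_i$ equals $m$.
For fixed $\eps$, the better of our two randomized bounds is never worse
than the earlier ones, and it is better whenever $m=n^{o(1)}$.
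The time is polynomial in $N$ when $m$ is bounded,
and it remains so if a constant number of the players
have as many as $2^{n^{1/3}}$ actions.

\begin{table}[t]
  \begin{center}
  \renewcommand{\arraystretch}{1.35}
  \begin{tabular}{rll}
    \cite{BP,BBP}: & $\eps^{-2}\log(nm/\eps)$ & deterministic\\
    \cite{BBP}: & $(m/\log m)\,\log(\log(nm)/\eps)$ & deterministic\\ \hline
    Proposition~\ref{warmup}: & $\eps^{-2}\log m\,\log(2+\log n/\log m)$
      & Las Vegas\\
    Theorem~\ref{main}: & $\eps^{-2}\log m\,\log\log m$ & Las Vegas\\
    Corollary~\ref{determ}: &
      $\eps^{-2}\log m\,\log\log m\,\log(m\log n/\eps)$ & deterministic
  \end{tabular}
  \end{center}
  \caption{Each entry $f$ stands for a running time of $N^{O(f)}$.}
  \label{results}
\end{table}

\paragraph{Sparsity:}
Give each action an independent Gumbel bonus of scale $1/\beta$.
We show that, with high probability, \emph{every exact} equilibrium
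of the resulting game uses $O(\beta^2\log\log m+\log m)$ actions per player
on average.
It follows that every game has an $\eps$-well-supported equilibrium
whose average support is bounded independently of $n$ and is polylogarithmic
in $m$.

\paragraph{Tightness:}
Consider two players and any constant $c>0$.
The exponential-time hypothesis for PPAD rules out the exponent
$(\log m)^{1-c}$ for some constant $\eps$ \cite{Rub}.
Together with the PCP conjecture for PPAD,
it rules out $(\log m/\eps^2)^{1-c}$ \cite{Gol}.
If these hypotheses hold for randomized algorithms,
then among exponents valid for all $n$, ours is optimal
up to lower-order factors.

\section{Related Work}

Alth\"ofer \cite{Alt} and Lipton and Young \cite{LY}
obtained sparse strategies for zero-sum games by sampling,
and Young \cite{Young} constructed them by oblivious rounding.
Lipton, Markakis, and Mehta \cite{LMM} extended the sampling argument
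to Nash equilibria.
For fixed $\eps$, their sample size grows about quadratically with $n$.
H\'emon, de Rougemont, and Santha \cite{HRS} made the growth linear,
and Babichenko, Barman, and Peretz \cite{BP,BBP} made it logarithmic.
The latter work is the closest to ours, and Lemma~\ref{mgf} comes from it.

Daskalakis and Papadimitriou \cite{DP} and Babichenko and Peretz \cite{BP}
analyzed guessing the samples uniformly at random,
which is fast when some equilibrium has nearly maximal entropy.
Arieli and Babichenko \cite{AB} removed the dependence on $n$
for \emph{weak} equilibria, in which a constant fraction of the players
may be far from best responses.
They also showed that satisfying every player is a real obstacle to rounding:
there are games in which no corner of the grid cell around the unique
equilibrium is a $0.1$-equilibrium,
when the grid has $o(\sqrt{\log n})$ steps.

Several of our tools are classical.
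Play by exponential weights is studied in \cite{FL,FS},
and its fixed points are the logit equilibria of \cite{MP}.
The link between logit choice and Gumbel noise is in \cite{McF}.
Lemma~\ref{volume} is a Kac--Rice type estimate;
McLennan \cite{McL} used related integral formulas
to count the equilibria of random games.
Our urn is the Krichevsky--Trofimov estimator \cite{KT}.

\section{Introductory Example: Logit Equilibria}\label{example}

We first round a single unknown profile.
This already replaces the $\log n$ in the exponent
by a factor of at most $\log\log n$.
Throughout the paper, let
\[
  \lambda_i=\ceil{\log_2 4m_i},\quad
  \mu=\ceil{\log_2 8M},\quad
  K=\ceil{8\mu/\eps^2},\quad
  \beta_i=4\lambda_i/\eps,\quad
  b_i=\beta_i^2/8,
\]
\[
  \Phi_i(x)=\sum_a e^{\beta_i u_{i,a}(x)},\qquad
  y_{i,a}(x)=e^{\beta_i u_{i,a}(x)}/\Phi_i(x).
\]

\subsection{Existence:}
A \emph{$t$-sample} of a profile $x$ is the random profile $q$
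in which $q_i$ is the empirical distribution of $t$ draws from $x_i$,
all draws being independent.
The next lemma is the averaging argument of \cite{BP},
applied to the moment generating function.

\begin{lemma}\label{mgf}
  Let $F$ take values in $[0,1]$ and let $q$ be a $t$-sample of $x$.
  Then $\E F(q)=F(x)$, and $\E e^{z(F(q)-F(x))}\le e^{z^2/(8t)}$
  for all real $z$.
\end{lemma}
\begin{proof}
  Index player $i$'s draws $a_i^r$ by the residues $r$ modulo $t$.
  Then $F(q)$ is the average, over all $(j_1,\dots,j_n)$, of
  \[
    \frac1t\sum_{r} F\big(a_1^{j_1+r},\dots,a_n^{j_n+r}\big).
  \]
  Each of these is the mean of $t$ independent variables in $[0,1]$
  with expectation $F(x)$.
  Each therefore satisfies both claims, by Hoeffding's lemma \cite{Hoe}.
  By linearity and the convexity of the exponential, so does their average.
\end{proof}

\begin{corollary}\label{round}
  With probability at least $1/2$, a $K$-sample of $x$ changes
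  every $u_{i,a}$ and every $u_i$ by at most $\eps/4$.
\end{corollary}
\begin{proof}
  There are at most $2M$ such functions.
  By Lemma~\ref{mgf} and Markov's inequality, each changes by more than
  $\eps/4$ with probability at most $2e^{-K\eps^2/8}\le 1/(4M)$.
\end{proof}

By Brouwer's theorem there is a profile $x^*$ with
$x^*_{i,a}=y_{i,a}(x^*)$ for all $i$ and $a$.
The entropy of $x_i^*$ equals $\ln\Phi_i(x^*)-\beta_iu_i(x^*)$
and is at most $\lambda_i$.
Since $\ln\Phi_i(x^*)\ge\beta_i\max_a u_{i,a}(x^*)$,
the profile $x^*$ is an $(\eps/4)$-equilibrium.
By Corollary~\ref{round}, a $K$-sample of $x^*$ is an $\eps$-equilibrium
with probability at least $1/2$.

\subsection{Construction:}
Draw the sample in rounds, one action per player per round,
and let $q^t$ be the empirical profile after $t$ rounds.
The next action should come from $y_i(x^*)$, which is unknown.
We guess it from
\begin{equation}\label{guess}
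  p^t_{i,a}=
  \begin{cases}
    1/m_i & \text{if } t\le b_i/\lambda_i,\\
    y_{i,a}(q^t) & \text{otherwise.}
  \end{cases}
\end{equation}
Note that $p_i^t$ depends only on the actions of players other than $i$.
Define $d_i(0)=\lambda_i$ and $d_i(t)=\min(\lambda_i,b_i/t)$ for $t>0$.

\begin{lemma}\label{estimator}
  Let $x$ be any profile and let $q^t$ be a $t$-sample of $x$.
  Then $\E\ln p^t_{i,a}\ge \ln y_{i,a}(x)-d_i(t)$ for all $i$ and $a$.
\end{lemma}
\begin{proof}
  If $t\le b_i/\lambda_i$, then $d_i(t)=\lambda_i\ge\ln m_i$,
  and the claim holds because $y_{i,a}(x)\le1$.
  Otherwise, Lemma~\ref{mgf} applied to each term of $\Phi_i$ gives
  \begin{equation}\label{uniform}
    \E\Phi_i(q^t)\le e^{b_i/t}\,\Phi_i(x).
  \end{equation}
  By Jensen's inequality,
  \[
    \E\ln p_{i,a}^t
    =\beta_iu_{i,a}(x)-\E\ln\Phi_i(q^t)
    \ge\beta_iu_{i,a}(x)-\ln\Phi_i(x)-b_i/t.\qedhere
  \]
\end{proof}

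Since $d_i$ is non-increasing, comparison with an integral shows that,
for real $T\ge b_i/\lambda_i$,
\begin{equation}\label{harmonic}
  \sum_{0\le t<T}d_i(t)\le\lambda_i+b_i\big(1+\ln(T\lambda_i/b_i)\big).
\end{equation}

\begin{figure}[t]
  \begin{tabbing}
    99.\ \=\hspace{3ex}\=\kill
    {\sc Imitate-Sampling}$(u,\eps)$\\
    1.\>{\bf for} $t=0,\dots,K-1$\\
    2.\>\>each player $i$ plays an action drawn from $p_i^t$\\
    3.\>{\bf return} $q^K$
  \end{tabbing}
  \caption{Imitating the rounding of a logit equilibrium.}
  \label{fig-simple}
\end{figure}

\begin{proposition}\label{warmup}
  The algorithm in Figure~\ref{fig-simple} returns an $\eps$-equilibrium
  with probability at least $e^{-2D}/4$, where
  $D=\sum_i\big[\lambda_i+b_i\big(1+\ln(5\mu/\lambda_i)\big)\big]$.
\end{proposition}
\begin{proof}
  Let $P$ be the law of $K$ rounds of draws from $x^*$,
  and let $Q$ be the law of the algorithm's play.
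  Since $x^*=y(x^*)$, Lemma~\ref{estimator} bounds their relative entropy:
  \[
    {\rm KL}(P\|Q)
    =\sum_{i}\sum_{t<K}\sum_a x^*_{i,a}\,
      \E_P\big[\ln y_{i,a}(x^*)-\ln p^t_{i,a}\big]
    \le\sum_i\sum_{t<K}d_i(t).
  \]
  This is at most $D$, by (\ref{harmonic}) and
  $1\le K\lambda_i/b_i\le5\mu/\lambda_i$.
  Let $G$ be the event that $q^K$ is an $\eps$-equilibrium.
  Then $P(G)\ge1/2$, and data processing gives
  ${\rm KL}(P\|Q)\ge P(G)\ln(1/Q(G))-\ln2$.
  The bound on $Q(G)$ follows.
\end{proof}

When every $m_i$ equals $m$, we have $\mu/\lambda_i=O(1+\log n/\log m)$.
Repeating the algorithm until it succeeds
gives the third line of Table~\ref{results}.

\paragraph{Obliviousness:}
The sum $\Phi_i$ is the pessimistic estimator of Hoeffding's bound,
summed over player $i$'s actions.
It plays the part it does in \cite{Young}.
Inequality (\ref{uniform}) bounds all of its terms by the same factor,
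whatever $x$ may be, and the guess (\ref{guess}) is read off from it
using only the earlier choices.

\paragraph{Where $n$ remains:}
The harmonic sum (\ref{harmonic}) runs up to $K$, which grows with $n$.
We would like to stop it at $t=b_i$.
The later rounds are spent on matching one particular profile
ever more closely.
We avoid this cost by aiming at a whole distribution of profiles.

\section{Algorithm for Any Number of Players}\label{general}

\subsection{Existence:}
Let the $g_{i,a}$ be independent standard Gumbel variables,
so that $\Pr[g_{i,a}\le z]=\exp(-e^{-z})$.
In the \emph{bonus game}, player $i$ receives an extra $g_{i,a}/\beta_i$
for playing $a$. This game is used only in the analysis.
It has an exact equilibrium for every $g$ \cite{Nash}.

\begin{lemma}\label{small}
  With probability at least $2^{-n}$, every equilibrium of the bonus game
  is an $(\eps/2)$-well-supported equilibrium of the given game.
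\end{lemma}
\begin{proof}
  Each $g_{i,a}$ lies outside $[-\ln\lambda_i,\lambda_i]$
  with probability at most $2e^{-\lambda_i}\le1/(2m_i)$.
  So, independently for each player and with probability at least $1/2$,
  her bonuses differ by at most $2\lambda_i/\beta_i=\eps/2$.
\end{proof}

Next we bound how strongly the equilibria of the bonus game can concentrate.
For a tuple $S=(S_1,\dots,S_n)$ of non-empty action sets, write $s_i=|S_i|$,
and let $\Delta_S$ be the set of profiles with exactly these supports.
We give $\Delta_S$ coordinates by omitting one action $r_i\in S_i$
for each player, and $dx$ denotes Lebesgue measure in these coordinates.
It does not depend on the choice of the $r_i$.
If $\Delta_S$ is a single point, $dx$ is a unit mass.

\begin{lemma}\label{volume}
  For any semialgebraic set $A$ of profiles,
  the probability that the bonus game has an equilibrium in $A$ is at most
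  \[
    \sum_S\int_{A\cap\Delta_S}\ \prod_i\bigg[(s_i-1)!\;\beta_i^{s_i-1}
    \prod_{a\in S_i}\frac{y_{i,a}(x)}{\sqrt{x_{i,a}}}\bigg]\,dx.
  \]
\end{lemma}
\begin{proof}
  It suffices to treat one $S$.
  A profile $x\in\Delta_S$ is an equilibrium of the bonus game exactly when
  there are reals $h_i$, and slacks $z_{i,a}\ge0$ for $a\notin S_i$, such that
  \begin{equation}\label{param}
    g_{i,a}=
    \begin{cases}
      h_i-\beta_iu_{i,a}(x) & (a\in S_i),\\
      h_i-\beta_iu_{i,a}(x)-z_{i,a} & (a\notin S_i).
    \end{cases}
  \end{equation}
  Regard (\ref{param}) as a polynomial map $\Psi$ from $(x,h,z)$ to $g$.
  Both sides have dimension $M$.
  The event in question is $g\in\Psi(\Omega)$,
  where $\Omega$ consists of the triples with $x\in A\cap\Delta_S$
  and $z\ge0$.
  Let $\phi$ be the density of $g$.
  By the area formula \cite[\S3.3]{EG}, which counts each point of
  $\Psi(\Omega)$ at least once, the probability of this event is at most
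  \begin{equation}\label{area}
    \int_\Omega\phi(\Psi(x,h,z))\,|\det\Psi'(x,h,z)|\;dz\,dh\,dx.
  \end{equation}

  \emph{The determinant.}
  Each $z_{i,a}$ occurs in just one row, with coefficient $-1$,
  so these rows and columns can be deleted.
  Now subtract row $(i,r_i)$ from player $i$'s other rows.
  Then $h_i$ also occurs in just one row.
  Hence $|\det\Psi'|=|\det J(x)|\prod_i\beta_i^{s_i-1}$,
  where $J$ is the Jacobian on $\Delta_S$ of the functions
  $u_{i,a}-u_{i,r_i}$, for $a\in S_i\setminus\{r_i\}$.

  Each of these functions is $F(x)$ for some $F$ with values in $[-1,1]$.
  Let $v$ be a tangent vector to $\Delta_S$,
  so that $\sum_{a\in S_j}v_{j,a}=0$ for each $j$.
  With the actions $a_1,\dots,a_n$ drawn from $x$,
  the derivative of $F(x)$ along $v$ is
  \[
    \E\Big[F(a_1,\dots,a_n)\sum_j \frac{v_{j,a_j}}{x_{j,a_j}}\Big].
  \]
  The terms of the inner sum are independent and have mean zero.
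  By Cauchy--Schwarz, the square of the derivative is at most
  $\sum_j\sum_{a\in S_j}v_{j,a}^2/x_{j,a}$.
  Let $H$ be the matrix of this quadratic form in our coordinates.
  We have shown that every row of $JH^{-1/2}$ has length at most $1$.
  So Hadamard's inequality gives $|\det J|\le\sqrt{\det H}$.
  The block of $H$ for player $j$ is
  ${\rm diag}(1/x_{j,a})_{a\ne r_j}+\mathbf 1\mathbf 1^T/x_{j,r_j}$,
  and its determinant is $\prod_{a\in S_j}1/x_{j,a}$.
  Thus
  \begin{equation}\label{det}
    |\det\Psi'|\le\prod_i\beta_i^{s_i-1}\prod_{a\in S_i}x_{i,a}^{-1/2}.
  \end{equation}

  \emph{The density.}
  Fix $x$. The integral of $\phi\circ\Psi$ over $z$ and $h$
  is a product over the players.
  The Gumbel density is $e^{-g}\exp(-e^{-g})$,
  and integrating over $z_{i,a}$ replaces it by the distribution function.
  So player $i$'s factor is
  \[
    \int_{-\infty}^\infty
    \Big(\prod_{a\in S_i}e^{\beta_iu_{i,a}(x)-h_i}\Big)
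    \exp\big(-e^{-h_i}\Phi_i(x)\big)\,dh_i
    =(s_i-1)!\prod_{a\in S_i}y_{i,a}(x).
  \]
  Substituting this and (\ref{det}) into (\ref{area}) proves the lemma.
\end{proof}

\subsection{Construction:}
The integrand in Lemma~\ref{volume} suggests a random experiment.
The factors $x_{i,a}^{-1/2}$ ask for weights drawn from a Dirichlet
distribution, which a P\'olya urn provides.
The factors $y_{i,a}(x)$ ask for each action in the support to be drawn
from $y_i(x)$. This is circular, because $x$ is not known until its support
has been drawn.
As in \S\ref{example}, we break the circle by rounding $x$
and guessing from the samples seen so far.
The result is the algorithm in Figure~\ref{fig-main}.

\begin{figure}[t]
  \begin{tabbing}
    99.\ \=\hspace{3ex}\=\hspace{3ex}\=\kill
    {\sc Find-Equilibrium}$(u,\eps)$\\
    1.\>$k\leftarrow\ceil{\max_i b_i}$\\
    2.\>each player $i$ picks $s_i\ge1$ with probability $2^{-s_i}$,\\
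      \>\>and fills an urn with one ball of each of $s_i$ colors\\
    3.\>{\bf for} $t=0,\dots,k-1$, each player $i$ does the following\\
    4.\>\>draw a color $c$ from the urn\\
    5.\>\>{\bf if} $c$ has no label, draw its label $\ell_i(c)$ from $p_i^t$\\
    6.\>\>play the action $\ell_i(c)$\\
    7.\>each player $i$ labels her remaining colors
        by independent draws from $p_i^k$\\
    8.\>each player draws $K$ more colors\\
    9.\>{\bf return} the empirical distributions of the labels
        of these last $K$ draws
  \end{tabbing}
  \caption{The main algorithm. Each ball drawn is put back
    together with two more of its color.
    The distributions $p_i^t$ are given by (\ref{guess}),
    where $q^t$ is the empirical profile of the actions played in line~6.}
  \label{fig-main}
\end{figure}

We use the standard description of the urn \cite{BM}.
Its draws have the same law as independent draws from a hidden probability
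vector $w_i$ on the $s_i$ colors, where $w_i$ has density
\[
  \frac1{B(s_i)}\prod_c w_{i,c}^{-1/2},
  \qquad B(s)=\frac{\pi^{s/2}}{\Gamma(s/2)}.
\]
The weights $w$ and the labels $\ell$ determine a \emph{hidden profile}
$\hat x$, given by $\hat x_{i,a}=\sum_{c:\,\ell_i(c)=a}w_{i,c}$.
Conditioned on $w$ and on everything that happens in lines 1--7,
the output is a $K$-sample of $\hat x$.

For use in \S\ref{approx}, we allow lines 5 and 7 to replace $p_i^t$
by any distribution that is determined by the history
and is at least $p_i^t/2$ in every coordinate.
Let $C_i=\lambda_i+b_i(1+\ln\lambda_i)$.

\begin{lemma}\label{labels}
  Fix $s$, $w$, and a labeling $\ell$, and let $x$ be the hidden profile
  that they determine.
  Given $s$ and $w$, the algorithm chooses $\ell$ with probability at least
  \[
    \prod_i\Big[e^{-C_i}(2e)^{-s_i}\prod_{c}y_{i,\ell_i(c)}(x)\Big].
  \]
\end{lemma}
\begin{proof}
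  Let $\sigma$ record the colors drawn in line~4.
  Let $T(i,c)$ be the value of $t$ when player $i$ first draws $c$,
  or $k$ if she does not draw it in line~4.
  Together, $\sigma$ and $\ell$ determine every $q^t$ and every $p^t_i$.
  By the chain rule and Jensen's inequality,
  the probability of $\ell$ is at least
  \begin{equation}\label{jensen}
    \E_\sigma\prod_{i,c}\tfrac12\,p^{T(i,c)}_{i,\ell_i(c)}
    \ \ge\ \prod_{i,c}\tfrac12
    \exp\Big(\E_\sigma\ln p^{T(i,c)}_{i,\ell_i(c)}\Big).
  \end{equation}
  In these expectations $\ell$ is fixed and the colors are independent
  draws from $w$. So $q^t$ is a $t$-sample of $x$.
  Moreover, $T(i,c)$ depends only on player $i$'s draws,
  while $p^t_i$ depends only on the other players' draws.
  We may therefore condition on $T(i,c)$ and apply Lemma~\ref{estimator}:
  \[
    \E_\sigma\ln p^{T(i,c)}_{i,\ell_i(c)}
    \ge\ln y_{i,\ell_i(c)}(x)-\E_\sigma d_i(T(i,c)).
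  \]
  A color with $T(i,c)\ge b_i$ has $d_i(T(i,c))\le1$.
  The other colors have $T(i,c)<k$,
  and their values of $T(i,c)$ are distinct,
  since a player draws one color per round.
  By (\ref{harmonic}), for every $\sigma$,
  \[
    \sum_c d_i(T(i,c))\le s_i+\sum_{0\le t<b_i}d_i(t)\le s_i+C_i.
  \]
  Substituting into (\ref{jensen}) completes the proof.
\end{proof}

The two estimates now fit together. Define
\[
  \Lambda=\sum_i\big[\lambda_i+\beta_i^2(400+\ln\lambda_i)\big].
\]

\begin{lemma}\label{dominate}
  For any semialgebraic set $A$ of profiles,
  \[
    \Pr[\text{the bonus game has an equilibrium in }A]
    \ \le\ e^{\Lambda}\,\Pr[\hat x\in A].
  \]
\end{lemma}
\begin{proof}
  Count only the outcomes in which each player's labels are distinct.
  There are $\prod_i s_i!$ such labelings with a given tuple of supports $S$.
  For each of them, $w\mapsto\hat x$ just renames the coordinates.
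  By Lemma~\ref{labels},
  \[
    \Pr[\hat x\in A]\ge\sum_S\int_{A\cap\Delta_S}\ \prod_i
    \bigg[\frac{s_i!\;e^{-C_i}}{(4e)^{s_i}B(s_i)}
    \prod_{a\in S_i}\frac{y_{i,a}(x)}{\sqrt{x_{i,a}}}\bigg]\,dx.
  \]
  Divide player $i$'s factor in Lemma~\ref{volume} by her factor here.
  Writing $s=s_i$ and using $\beta_i\ge1$, the quotient is
  \[
    e^{C_i}\,\frac{(4e)^s\beta_i^{s-1}\pi^{s/2}}{s\,\Gamma(s/2)}
    \ \le\ e^{C_i}\,\frac{(16\pi e^2\beta_i^2)^{s/2}}{\Gamma(s/2+1)}
    \ \le\ \exp\big(C_i+16\pi e^2\beta_i^2\big).
  \]
  The last step uses
  $\Gamma(r+1)\ge\int_z^\infty z^re^{-t}\,dt=z^re^{-z}$ for $r,z>0$.
  Since $16\pi e^2<372$, the product of the quotients is at most $e^\Lambda$.
\end{proof}

\begin{theorem}\label{main}
  The algorithm in Figure~\ref{fig-main} returns an $\eps$-well-supported
  equilibrium with probability at least $2^{-n-1}e^{-\Lambda}$.
  Consequently, a Las Vegas algorithm finds such an equilibrium
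  in expected time
  \[
    \exp\Big(O\Big(\eps^{-2}\sum_i\log^2m_i\,\log\log m_i\Big)\Big)
  \]
  times a polynomial in the input length.
  When every $m_i$ equals $m$, the first factor is
  $N^{O(\log m\,\log\log m/\eps^2)}$.
\end{theorem}
\begin{proof}
  Let $A$ be the set of $(\eps/2)$-well-supported equilibria
  of the given game.
  By Lemmas~\ref{small} and~\ref{dominate},
  $\Pr[\hat x\in A]\ge2^{-n}e^{-\Lambda}$.

  Suppose $\hat x\in A$. The output $q$ is a $K$-sample of $\hat x$,
  so it uses only actions in the support of $\hat x$.
  With probability at least $1/2$, it changes each $u_{i,a}$
  by at most $\eps/4$ (Corollary~\ref{round}).
  It is then $\eps$-well-supported.

  Repeat the algorithm, testing each output exactly, until one passes.
  A run and its test take expected time polynomial in the input length
  and $1/\eps$ (\S\ref{approx}).
  Finally, $n+\Lambda=O(\eps^{-2}\sum_i\lambda_i^2\ln\lambda_i)$,
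  and $\log N\ge n\log m$ when every $m_i$ equals $m$.
\end{proof}

\section{Sparse Equilibria}

The proof of Lemma~\ref{dominate} did not use the relation between
$\beta_i$ and $\eps$.
It holds for any $\beta_i\ge1$, with $b_i$ and $\Lambda$ defined accordingly.
Because the hidden profile is usually sparse,
so are all equilibria of the bonus game.

\begin{theorem}\label{sparse}
  For any game and any $\beta_1,\dots,\beta_n\ge1$,
  the probability that the bonus game has an equilibrium
  of total support at least $L$ is at most $e^\Lambda2^n(3/4)^L$.
\end{theorem}
\begin{proof}
  The total support of $\hat x$ is at most $\sum_is_i$.
  The $s_i$ are independent, and $\E(4/3)^{s_i}=2$.
  By Markov's inequality, $\Pr[\sum_is_i\ge L]\le2^n(3/4)^L$.
  Now apply Lemma~\ref{dominate}.
\end{proof}

For two players with $m$ actions and $\beta_1=\beta_2=\beta$,
this bounds the support of every exact equilibrium by
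$O(\beta^2\log\log m+\log m)$, with probability at least $1-1/m$.
We now return to $\beta_i=4\lambda_i/\eps$.

\begin{corollary}\label{determ}
  Let $L=\ceil{4(\Lambda+2n)}$ and $m=\max_im_i$.
  Every game has an $\eps$-well-supported equilibrium
  of total support less than $L$
  in which all probabilities are multiples of $1/K$.
  One can be found deterministically by testing at most $(2mK)^L$ profiles.
\end{corollary}
\begin{proof}
  For this $L$, the probability in Theorem~\ref{sparse} is less than $2^{-n}$.
  By Lemma~\ref{small}, there is thus a $g$ for which every equilibrium
  of the bonus game has total support less than $L$
  and is $(\eps/2)$-well-supported in the given game.
  Take one such equilibrium.
  As in the proof of Theorem~\ref{main},
  some $K$-sample of it is $\eps$-well-supported.

  To list the candidates, choose the support sizes in at most $2^L$ ways.
  Then choose an action and a multiplicity for each support element,
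  in at most $(mK)^L$ ways.
\end{proof}

\section{Using Approximate Weights}\label{approx}

The numbers $u_{i,a}(q^t)$ are rational,
and can be computed exactly from the tables in polynomial time.
So can the final test.
Only the exponentials in (\ref{guess}) need to be approximated.

Replace each $e^{\beta_iu_{i,a}(q^t)}$ by a rational number
that is between $1-1/K$ and $1$ times its value, and then normalize.
This needs $O(\beta_i+\log K)$ bits per weight,
and gives a distribution $\tilde p_i^t\ge(1-1/K)\,p_i^t$.
Since $K\ge2$, this is within the slack allowed in Lemma~\ref{labels}.
In Proposition~\ref{warmup}, it increases the relative entropy by at most
$-nK\ln(1-1/K)\le2n$, which does not affect the bound
in Table~\ref{results}.

Every random choice is now from a rational distribution,
and can be made exactly from fair coins in expected polynomial time.
Each $s_i$ has mean $2$, and there are $k+K$ rounds.
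So a run of either algorithm takes expected time
polynomial in the input length and $1/\eps$.

\section{Conclusion}

\paragraph{The remaining factor:}
The factor $\log\log m$ comes from the harmonic sum (\ref{harmonic})
between $t=b_i/\lambda_i$ and $t=b_i$.
Proposition~\ref{warmup} avoids it when $n$ is polynomial in $m$.
We do not know whether time $N^{O(\log m/\eps^2)}$ is possible for all $n$.

\paragraph{Derandomization:}
The exponent in Corollary~\ref{determ} exceeds that of Theorem~\ref{main}
by a factor of $\log(mK)$, because the search must list every support
and every choice of weights.
We have not been able to match Theorem~\ref{main} deterministically.

\paragraph{Granularity:}
Our equilibria have small supports on average,
but their denominator $K$ still grows like $\log n$.
We have not addressed the question in \cite{BP,AB}
of how small the denominator can be.
Theorem~\ref{main} shows that the exponent in the running time
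can be freed from $n$ without answering it.

\end{document}
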